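\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}
\newcommand\E{{\mathbb{E}}}
\newcommand\F{{\mathbb{F}}}
\newcommand\sD{{\mathcal{D}}}
\newcommand\sF{{\mathcal{F}}}
\newcommand\eps{\varepsilon}
\newcommand\ip[2]{\langle #1,#2\rangle}

\title{An algorithm for chromatic number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for every $\eps>0$, the chromatic number of any $n$-vertex graph can be computed in randomized time $O(2^{n-n^{1/2-\eps}})$. This improves on the $2^n\,\mathrm{poly}(n)$-time algorithm of Bj\"orklund, Husfeldt and Koivisto. The main step solves $k$-coloring in time $2^{(1-\Omega(1/k^{1+\eps}))n}$, where $k$ may grow with $n$.
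\end{abstract}

\section{Introduction}
Our subject is the best-known case of set cover with large sets:
\begin{problem}[\textsc{$k$-coloring}]
Given an $n$-vertex graph $G=(V,E)$ and an integer $k$, decide if $V$ can be covered by $k$ independent sets.
\end{problem}

Inclusion--exclusion solves this problem, and its list version, in time $O^*(2^n)$\footnote{$O^*$ hides factors polynomial in $n$.} \cite{BHK09}. For covers by sets of size at most $k$, Alman, Li and Pratt \cite{ALP26} saved a fraction $1/k-O(k^{-3/2})$ of the exponent and asked how much more can be saved. For small sets the answer is now ``almost everything.'' After the refutation of the Exponential Time Hypothesis \cite{Ope26,Cla26}, the set cover conjecture was refuted too \cite{KKN26,CMZ26}, and sets of size $o(\sqrt{\log n})$ can be handled in subexponential time \cite{KKN26}.

Color classes are usually far larger than this, so the central question remains:
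\begin{question}\label{q:main}
Can the chromatic number be computed in time $(2-\eps)^n$ for some $\eps>0$?
\end{question}
We do not resolve Question~\ref{q:main}. We show that a fraction of about $1/k$ of the exponent can be saved when $k$ is the \emph{number of colors}. This gives a saving of $2^{n^{1/2-\eps}}$ on every graph.

\paragraph{Related work.}
For each fixed $k$, Pratt \cite{Pra26} and Zamir \cite{Zam26} solved \textsc{$k$-coloring} in time $(2-\eps_k)^n$, and subexponential time now follows from the algorithms for SAT (see \cite{KPSXZ26}). At the other extreme, Nederlof \cite{Ned16} obtained exponential savings for $k=\Omega(n)$. A positive answer to Question~\ref{q:main} was derived from the asymptotic rank conjecture in \cite{BCHKP25}. For general graphs, we know of no published unconditional bound that beats $2^n$ by a superpolynomial factor.

\paragraph{Our results.}
\begin{theorem}\label{thm:main}
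For every $\eps>0$, there is a randomized algorithm that computes the chromatic number in time $O(2^{n-n^{1/2-\eps}})$.
\end{theorem}
\begin{theorem}\label{thm:k}
For every $\eps>0$, there is a randomized algorithm that solves \textsc{$k$-coloring} for all $k\le\sqrt n$ in time $O^*(2^{n-\Omega(n/k^{1+\eps})})$. The implied constants depend only on $\eps$.
\end{theorem}

Both algorithms use exponential space. As in \cite{Koi09,Ned16,ALP26}, the aim is to avoid most subsets of size about $n/2$. Suppose first that many vertices have degree about $k$ or more. A union of half of the color classes then cuts slightly more edges than a random set. We turn this into a statistic that places the union at Hamming distance about $n/\sqrt k$ from typical sets, so that few sets lie below it. If instead few vertices have such a large degree, we guess their colors. This leaves a list coloring instance in which each color is available to few vertices, and we solve that algebraically with exponential savings. Much of the work goes into handling classes of very different sizes.

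Splitting by degree and using containers \cite{KW82} for coloring are ideas of Zamir \cite{Zam21,Zam23}. The algebraic step was suggested by the decompositions of the identity matrix in \cite{Ope26,ALPPW26}. It uses the sphere construction of Behrend \cite{Beh46}, much as in \cite{AMS12}. We need the algorithm of \cite{Ope26} itself only for polylogarithmically many colors.

The savings of about $n/k$ for few colors and about $k$ for many colors meet at $k=\sqrt n$. This suggests a next step:
\begin{question}
Can the chromatic number be computed in time $2^{n-n^{0.501}}$?
\end{question}

\section{Preliminaries}

We write $\log$ for $\log_2$, assume that $n$ is large in terms of $\eps$, and omit harmless rounding.

If $G$ is $k$-colorable, we fix one $k$-coloring for the analysis and discard its empty classes. The \emph{weight} of a class $c$ is $w_c\coloneqq|c|/n$. A set $A$ of classes has weight $w(A)\coloneqq\sum_{c\in A}w_c$. A \emph{cut} is a union of classes. A \emph{test} is an algorithm that accepts only $k$-colorable graphs.

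\begin{theorem}[Trimmed M\"obius inversion \cite{BHKK10}]\label{thm:trim}
Given a list of the members of a downward closed family $\sD\subseteq2^V$, we can compute $\chi(G[S])$ for all $S\in\sD$ in time $O^*(|\sD|)$.
\end{theorem}
Indeed, let $i(X)$ count the independent subsets of $X$. Then $G[S]$ is $t$-colorable exactly when $\sum_{X\subseteq S}(-1)^{|S\setminus X|}i(X)^t>0$, and the usual recurrences for $i$ and for these sums stay inside $\sD$.

Two downward closed families $\sD_1,\sD_2$ therefore give a test with running time $O^*(|\sD_1|+|\sD_2|)$. It looks for $S\in\sD_1$ with $V\setminus S\in\sD_2$ and $\chi(G[S])+\chi(G[V\setminus S])\le k$. It accepts whenever some cut lies in $\sD_1$ and has its complement in $\sD_2$.

\begin{theorem}[Contraction principle {\cite[Theorem 4.12]{LT91}}]\label{thm:contr}
Let $\mathcal T\subseteq\mathbb R^m$ be finite, let $\phi_1,\dots,\phi_m$ be $1$-Lipschitz with $\phi_i(0)=0$, and let $y\in\{\pm1\}^m$ be uniform. Then
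\[\E\max_{t\in\mathcal T}\Big|\sum_iy_i\phi_i(t_i)\Big|\le2\,\E\max_{t\in\mathcal T}\Big|\sum_iy_it_i\Big|.\]
\end{theorem}

A \emph{Boolean tensor network} over $\F_2$ is a graph in which each node has a table that maps $0/1$ assignments of its incident wires to $\F_2$. Its \emph{value} is the sum, over all assignments to the wires, of the product of the selected table entries. Parallel wires can be removed by subdividing them.

\begin{theorem}[{\cite[Theorem D.1]{Ope26}}]\label{thm:network}
Suppose a Boolean tensor network over $\F_2$ has $O(N)$ nodes and wires, maximum degree at most $N^{9/10}$, and explicit tables of total size $L$. Its value can be computed in time $(N+L)^{O(1)}2^{O(N/\sqrt{\log N})}$.
\end{theorem}

\section{The algorithm}

We use four subroutines, which are proved in Sections~\ref{sec:short}--\ref{sec:cuts}. The first two handle short lists and rare colors.

\begin{lemma}\label{lem:short}
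List coloring on at most $n$ vertices, with lists of size $(\log n)^{O(1)}$, can be solved in time $2^{o(n)}$ with error probability at most $2^{-3n}$.
\end{lemma}

\begin{lemma}\label{lem:rare}
For every $\delta\in(0,1/10]$ there is $\gamma>0$ such that the following holds. Let $|U|=n$ and $\log n\le q\le2\sqrt n$. For $a\in[q]$ let $\sF_a\subseteq2^{V_a}$, where $V_a\subseteq U$ and $|V_a|\le nq^{-\delta}$. In randomized time $O(2^{(1-\gamma)n})$, with no false positives, we can decide if $U=A_1\sqcup\dots\sqcup A_q$ for some sets $A_a\in\sF_a$.
\end{lemma}

The other two look for a cut with unusual statistics.

\begin{lemma}\label{lem:avoid}
There is a test that, given $Z\subseteq V$ and $w>0$, runs in time $O^*(2^{n-\Omega(w^2|Z|)})$. It accepts if some set $A$ of classes with $w(A)=w$ satisfies:
\begin{enumerate}[label=(\roman*),nosep]
\item at most $w|Z|/100$ vertices of $Z$ lie in classes of $A$;
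\item every class outside $A$ has weight at most $w$;
\item the classes outside $A$ of weight at most $w/100$ have total weight at least $0.499$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:cuts}
Let $M\ge\log n$ and $M^{100}\le\Delta\le2\sqrt n$. Let $R\subseteq V$ with $|R|\ge n/3$, and let $B$ be a set of edges of $G$ between $R$ and $V\setminus R$ with maximum degree at most $\Delta$. There is a test that, given this data, runs in time $O^*(2^{n-\Omega(n/(\Delta M^{30}))})$. It accepts if:
\begin{enumerate}[label=(\roman*),nosep]
\item every class has weight at most $M/\sqrt\Delta$;
\item the classes of weight more than $1/(M^{40}\sqrt\Delta)$ have total weight at most $M^{-40}$;
\item there is a set $A$ of classes, each with weight in $[1/(M\Delta),M/\Delta]$, such that at least $n\Delta/M$ edges of $B$ have their $R$-end in a class of $A$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:k}]
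Set
\[\lambda\coloneqq\frac{\min(\eps,1)}{10^5},\qquad j_0\coloneqq(\log n)^{10/\lambda},\qquad\omega\coloneqq\frac1{j_0\log^2n},\qquad J\coloneqq\frac{\log^3n}{\omega^2}.\]
For $j<j_0$ let $D(j)\coloneqq\log^4n/\omega^2$, and for $j\ge j_0$ let $D(j)\coloneqq j^{1-2\lambda}$. The numerical parameters that depend on the unknown coloring take polynomially many values. We try all of them, and abort any trial that exceeds the claimed running time.

\begin{algorithm}[h]
\caption{An algorithm for $k$-coloring.}
\ForEach{$X\subseteq V$ with $|X|\le0.499n$, and $t\le J$}{
Accept if $\chi(G[X])+t\le k$ and $G-X$ is $t$-colorable (Lemma~\ref{lem:short}).}
\ForEach{$j\in[k]$}{
Let $G'$ be a maximal subgraph of $G$ with maximum degree at most $D\coloneqq D(j)$

Let $H$ be the set of vertices of degree exactly $D$ in $G'$

\eIf{$|H|\le n/\log^2n$}{
Try all colorings of $H$, and extend them by Lemma~\ref{lem:short} or~\ref{lem:rare} (Case 1).}{
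Run Lemma~\ref{lem:avoid} on the sets $Z$ described in Case 2.

Run Lemma~\ref{lem:avoid} on $H$, and Lemma~\ref{lem:cuts} on random subgraphs of $G'$ (Case 3).}}
Reject if no trial has accepted.
\end{algorithm}

\paragraph{Correctness and running time.}
The only source of false positives is Lemma~\ref{lem:short}, which is called $O^*(2^n)$ times, so they have negligible probability. Suppose now that $G$ is $k$-colorable. We exhibit a trial that accepts within the time bound.

By Theorem~\ref{thm:trim} and Lemma~\ref{lem:short}, the first loop takes time $2^{(1-\Omega(1))n}$. It accepts if the $J$ largest classes have total weight at least $0.501$. Assume that they do not, so in particular $k>J$.

Let $j$ be the least number of classes with total weight at least $1/\log^2n$. Then
\begin{equation}\label{eq:j}
\text{any set of fewer than $j$ classes has weight less than $1/\log^2n$.}
\end{equation}
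Consider the iteration for this $j$, and let $w_1$ be the largest class weight.

\paragraph{Case 1: $|H|\le n/\log^2n$.}
By maximality of $G'$, the graph $G-H$ has maximum degree less than $D$. Guessing the colors of $H$ costs a factor $2^{O(n/\log n)}$. Give each remaining vertex the list of colors not used by its neighbors in $H$. A vertex whose list has more than $D$ colors can be colored last, so we delete it. If $j<j_0$, then $D$ is polylogarithmic and Lemma~\ref{lem:short} finishes in time $2^{o(n)}$.

Let $j\ge j_0$. Call a color \emph{popular} if it occurs in more than $nj^{-\lambda}$ lists. There are at most $j^{1-\lambda}<j$ popular colors, so by \eqref{eq:j} they are used on fewer than $n/\log^2n$ vertices. Guess these vertices and their colors, at a further cost of $2^{O(n/\log n)}$. Check that the guess is proper and respects the lists, and then delete these vertices and all popular colors.

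The lists have total size at most $nD$. So the other colors can be packed greedily into $j$ groups, some possibly empty, each occurring in at most $2nj^{-\lambda}$ lists. Let $V_a$ be the set of vertices whose lists meet group $a$. Let $\sF_a$ consist of the subsets of $V_a$ that are list colorable from that group. These families can be computed in time $2^{o(n)}$.

If at most $n/2$ vertices remain, we use the algorithm of \cite{BHK09}. Otherwise Lemma~\ref{lem:rare} applies with $q=j$ and $\delta=\lambda/2$. The total time is $2^{(1-\Omega(1))n}$.

\paragraph{Case 2: $|H|>n/\log^2n$ and $w_1^2D\ge\log^4n$.}
The second condition always holds when $j<j_0$, since then $w_1\ge\omega$. Let $I$ be the largest class. We find a large set that avoids $I$.

Write $N'$ for neighborhoods in $G'$, and start with $F=\emptyset$. While $|N'(F)|<|H|/4$ and some $v\in I\cap H$ has more than $D/2$ neighbors in $G'$ outside $N'(F)$, add $v$ to $F$. At the end $|F|\le2n/D$. If $|N'(F)|\ge|H|/4$, put $Z\coloneqq N'(F)$. Otherwise, let $Z$ be the set of vertices of $H$ with fewer than $D/2$ neighbors in $N'(F)$, again in $G'$. This excludes all of $I\cap H$, and it excludes at most $2|N'(F)|<|H|/2$ vertices of $H$. In both cases $Z\cap I=\emptyset$, $|Z|\ge|H|/4$, and $Z$ is determined by $F$.

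We try all sets $F$ of size at most $2n/D$ and apply Lemma~\ref{lem:avoid} with $A=\{I\}$. Conditions (i) and (ii) are clear. At most $100/w_1$ classes have weight more than $w_1/100$. This number is at most $J$ if $j<j_0$, and it is less than $j$ if $j\ge j_0$. So these classes have total weight less than $0.501$, which gives (iii). The time is
\[2^{O(n\log n/D)}\cdot2^{n-\Omega(w_1^2n/\log^2n)}=2^{n-\Omega(w_1^2n/\log^2n)}.\]
Finally, $w_1^2/\log^2n$ is at least $1/J$ if $j<j_0$, and at least $1/j$ if $j\ge j_0$. Both are at least $1/k$.

\paragraph{Case 3: $|H|>n/\log^2n$, $j\ge j_0$, and $w_1<\log^2n/\sqrt D$.}
Put $M_0\coloneqq j^{3\lambda}\ge\log^{30}n$. For $w$ a power of $1/2$, \emph{scale $w$} is the set of classes with weight in $(w/2,w]$. At most $\log n+1$ scales are nonempty. We choose a scale $w$ and numbers $\mu,M$ as follows.
\begin{enumerate}[label=(\alph*)]
\item If some scale $w\ge D^{-0.6}$ has total weight at least $M_0^{-41}$, choose it. Put $\mu\coloneqq M_0^{-41}$ and $M\coloneqq M_0^{42}$.
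\item Otherwise, the classes of weight more than $D^{-0.6}$ have total weight at most $M_0^{-40}$. The $j$ largest classes have total weight at least $1/\log^2n$, so some scale $w\ge1/(2j\log^2n)$ has total weight at least $1/\log^4n$. Choose it, and put $\mu\coloneqq1/\log^4n$ and $M\coloneqq M_0$.
\end{enumerate}
Let $A$ be a set of classes of scale $w$ with $\mu\le w(A)\le1/2$. Every class has weight at most $j^{-0.4}\le\mu/100$. So if at most $w(A)|H|/100$ vertices of $H$ lie in classes of $A$, then Lemma~\ref{lem:avoid} accepts on $Z=H$, and it saves $\Omega(\mu^2|H|)=\Omega(n/j)$ in the exponent. Assume that more vertices of $H$ lie in classes of $A$.

Let $\Delta\coloneqq2\min(D,1/w)$. Put each vertex in $R$ with probability $1/2$, and keep each edge of $G'$ between $R$ and $V\setminus R$ with probability $\Delta/(2D)$, all independently. Call the resulting edge set $B$. We check the hypotheses of Lemma~\ref{lem:cuts}.

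Since $w<2w_1$, we have $M^{100}\le j^{0.4}\le\Delta\le2\sqrt n$. By Chernoff's bound, $|R|\ge n/3$ and $B$ has maximum degree at most $\Delta$, except with probability $n^{-\omega(1)}$. Condition (i) follows from $\Delta\le2D$.

For (ii) in case (a), we have $\Delta\le2D^{0.6}$, so $1/(M^{40}\sqrt\Delta)>j^{-0.4}\ge w_1$ and no class is that large. In case (b), $1/(M^{40}\sqrt\Delta)>D^{-0.6}$, and (ii) holds by the description of that case.

For (iii), the weights in $A$ lie in the required range because $1/M\le\min(wD,1)=w\Delta/2\le1$. The expected number of edges of $B$ with $R$-end in a class of $A$ is at least $\mu|H|\Delta/800\ge2n\Delta/M$. This number never exceeds $n^2$, so it is at least $n\Delta/M$ with probability at least $n^{-2}$.

Thus one of $n^3$ random trials accepts with high probability. The saving in the exponent is $\Omega(n/(\Delta M^{30}))=\Omega(n/j^{1+3780\lambda})=\Omega(n/k^{1+\eps})$.
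\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We run a procedure for every $k$, amplify its success probability, and output the least $k$ accepted. If $\chi(G)\le\sqrt n$, Theorem~\ref{thm:k} suffices. So let $k=\chi(G)>\sqrt n$.

Repeatedly delete a maximum independent set from $G$, in total time $O^*(1.5^n)$. At some stage the remaining nonempty set $W$ has no independent subset larger than $2|W|\ln n/\sqrt n$, since otherwise $\lceil\sqrt n/2\rceil$ deletions would exhaust $V$.

Sample $t\coloneqq\sqrt n/(20\ln n)$ vertices of $W$ independently. Each one falls in the class of an earlier one with probability at most $1/10$, so all lie in different classes with probability at least $0.9^t$. Give them the colors $1,\dots,t$, and solve the remaining list coloring instance in time $O^*(2^{n-t})$. Repeating this $O(n\cdot0.9^{-t})$ times takes time $2^{n-\Omega(\sqrt n/\log n)}$.
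\end{proof}

\section{Short lists}\label{sec:short}

\begin{proof}[Proof of Lemma~\ref{lem:short}]
Let $\ell\ge2$ bound the list sizes. Form a conflict graph on the pairs $(v,c)$ with $c$ in the list of $v$, joining $(u,c)$ to $(v,c)$ whenever $uv\in E$. A solution picks one pair for each vertex, with no conflict.

While some pair has degree more than $\ell\log^2n$, branch on whether it is picked. If it is, delete its neighbors, and if not, delete the pair. A branch has at most $n/\log^2n$ positive answers, so there are $2^{O(n/\log n)}$ leaves. We may therefore assume that the conflict graph has polylogarithmic degree. Let $m$ be its number of edges.

\paragraph{Hashing the conflicts.}
For a choice $x$ of one pair per vertex, let $y_e(x)\in\F_2$ indicate that both ends of the conflict $e$ are picked. Let $t\coloneqq10n\log\ell$. Choose sets $E_1,\dots,E_t$ of conflicts, including each conflict in each set independently with probability $p\coloneqq10\log n/t$.

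A vector $y$ of Hamming weight $u\ge1$ has even parity on every $E_i$ with probability
\[\Big(\frac{1+(1-2p)^u}2\Big)^t\le\exp(-0.4\,t\min(pu,1)).\]
There are at most $\min(m^u,\ell^n)$ vectors $y(x)$ of weight $u$. By a union bound, with probability $1-o(1)$,
\begin{equation}\label{eq:hash}
\mathbf1[x\text{ has no conflict}]=\prod_{i=1}^t\Big(1+\sum_{e\in E_i}y_e(x)\Big)\qquad\text{for all }x.
\end{equation}
Also with probability $1-o(1)$, every $E_i$ has size at most some $d=(\log n)^{O(1)}$, and every conflict lies in $O(\log n)$ of these sets.

Split the vertices evenly into $z\coloneqq n^{1/4}$ clusters, and the factors of \eqref{eq:hash} evenly into $z$ blocks. Assign an independent random bit to each coloring of each cluster. Let $\Phi$ be the sum over $x$ of \eqref{eq:hash} times the $z$ bits selected by $x$. Given \eqref{eq:hash}, $\Phi=0$ if there is no solution. Otherwise $\Phi$ is a nonzero multilinear polynomial of degree $z$ in the bits, so $\Phi=1$ with probability at least $2^{-z}$. It suffices to evaluate $\Phi$ for $O(2^z)$ choices of the bits.

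\paragraph{Evaluating $\Phi$.}
We use the block encoding of \cite{KKN26}. A \emph{slot} is a triple consisting of a factor $i$, a conflict $e\in E_i$, and an end of $e$. It belongs to one block and one cluster. A term in the expansion of \eqref{eq:hash} selects at most one conflict from each factor, and hence at most $2t$ of the at most $2td$ slots.

We sum separately over the $2^{O(\sqrt n\log n)}$ ways to fix the number of selected slots for each block and cluster. For each block and cluster, encode their set of selected slots on wires between two corresponding nodes. The number of wires is at most
\[z^2+2t\log(\mathrm ed)=O(n(\log\log n)^2),\]
and each node has degree at most $n^{3/4}(\log n)^{O(1)}$.

The table of a block checks that its wires describe a valid selection. The table of a cluster sums the random bits of those colorings that contain all the pairs named by its selected slots. The values of these networks add up to $\Phi$, and Theorem~\ref{thm:network} computes each in time $2^{o(n)}$. Majority voting at each leaf gives the stated error bound.
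\end{proof}

\section{Rare colors}\label{sec:rare}

We place the families and the elements at points of a box. We then rewrite each variable as a sum of variables that are better aligned with the family using it, plus one of a few shared linear forms. After this, a suitable ordering of the families avoids typical subsets.

\begin{proof}[Proof of Lemma~\ref{lem:rare}]
Let $P\coloneqq\lfloor(\delta/2)\log q\rfloor$, and fix an odd number $Q=2K+1$ between $2^{3/\delta}$ and $2^{3/\delta+1}$. Then $Q^P=\Omega(q^{3/2})$ and $(2Q)^P\le q^{3/2+\delta}=O(n^{0.8})$.

Choose points $y_1,\dots,y_q\in\{-K,\dots,K\}^P$ with equal Euclidean norms and pairwise Hamming distances at least $P/10$. This can be done greedily: some sphere contains $Q^P/(K^2P+1)$ points of the box, and each choice excludes at most $2^PQ^{P/10}$ points.

Give each $e\in U$ an independent uniform point $z_e$ of the box, and let $\tilde z_e$ be $z_e$ minus the average of these $n$ points. If a partition $A_1,\dots,A_q$ exists, then by symmetry
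\begin{equation}\label{eq:start}
\sum_a\sum_{e\in A_a}\ip{y_a}{\tilde z_e}\ge0
\end{equation}
with probability at least $1/2$. Guess $|A_a|$ and $\sum_{e\in A_a}z_e$ for every $a$, and discard the sets of $\sF_a$ with other values. There are $2^{O(qP\log n)}=2^{o(n)}$ guesses. We keep only those that have total size $n$ and satisfy \eqref{eq:start}.

Work in $\F[x_e:e\in U]/(x_e^2)$, where $\F$ is a field of characteristic two with between $10q$ and $20q$ elements. Every linear form in this ring has square zero. Let $f_a\coloneqq\sum_{A\in\sF_a}r_{a,A}\prod_{e\in A}x_e$, with random coefficients $r_{a,A}\in\F$. By the Schwartz--Zippel lemma, it suffices to compute the coefficient of $\prod_{e\in U}x_e$ in $f_1\cdots f_q$.

\paragraph{Bundles.}
Partition the pairs $(a,e)$ with $e\in V_a$ into \emph{bundles}, so that the pairs in one bundle have the same value of $y_a+z_e$ and distinct values of $a$. With high probability, every $V_a$ has $O(nq^{-\delta}/Q^P+\log n)$ elements at each point of the box. There are at most $(2Q)^P$ values of $y_a+z_e$. So we can use
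\[r=O(2^Pnq^{-\delta}+(2Q)^P\log n)=O(nq^{-\delta/2}+n^{0.8}\log n)\]
bundles, and $r\log q=o(n)$. For distinct pairs $(a,e)$ and $(a',e')$ in one bundle,
\begin{equation}\label{eq:gain}
\ip{y_a}{z_{e'}-z_e}=\ip{y_a}{y_a-y_{a'}}=\tfrac12\|y_a-y_{a'}\|^2\ge P/20.
\end{equation}

For a bundle $W$, put $\ell_W\coloneqq\sum_{(a,e)\in W}x_e$. In $f_a$, rewrite each variable as
\[x_e=\ell_W+\sum_{(a',e')\in W,\ a'\ne a}x_{e'},\]
where $W$ is the bundle of $(a,e)$. Expand the product according to which pairs use the term $\ell_W$. Since $\ell_W^2=0$, at most one pair from each bundle does so. Hence $f_1\cdots f_q$ is a sum of at most $(q+1)^r=2^{o(n)}$ products $g_0g_1\cdots g_q$. Here $g_0$ is a product of forms $\ell_W$, and $g_a$ is what remains of $f_a$. Every $g_a$ has degree $o(n)$, so it has $2^{o(n)}$ monomials and can be computed in time $2^{o(n)}$.

Split each $g_a$ into components according to the size of a monomial's support and the sum of $z_e$ over that support. There are $2^{o(n)}$ ways to choose one nonzero component of each factor. Fix one. Let $n_a$ be the size and $s_a\in\mathbb R^P$ the sum of $\tilde z_e$ for the chosen component of $g_a$. The choice contributes only if $\sum_{a\ge0}n_a=n$ and $\sum_{a\ge0}s_a=0$.

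At most $r$ of the $n$ original variables were removed, and each of the others gained $P/20$ by \eqref{eq:gain}. So \eqref{eq:start} gives
\[\sum_{a\ge1}\ip{y_a}{s_a}\ge(n-r)P/20-2K^2Pr\ge nP/25.\]
Hence some coordinate $p$ has $\sum_a|s_{a,p}|\ge n/(25K)$.

\paragraph{Multiplying in a good order.}
Multiply the components in increasing order of $s_{a,p}/n_a$, with constants first. Plot the prefix sums of $s_{a,p}$ against those of $n_a$. This gives a convex function on $[0,n]$ that vanishes at both ends and has minimum at most $-n/(50K)$. It is therefore at most $-n/(200K)$ on $[n/4,3n/4]$.

Thus the support $X$ of any monomial in any prefix product satisfies
\[|X|\notin[n/4,3n/4]\qquad\text{or}\qquad\sum_{e\in X}\tilde z_{e,p}\le-\frac n{200K}.\]
By Hoeffding's inequality there are $2^{n-\Omega(n/K^4)}$ such sets. All other costs are factors of $2^{o(n)}$, and $K$ depends only on $\delta$.
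\end{proof}

\section{Avoided classes}\label{sec:avoid}

\begin{proof}[Proof of Lemma~\ref{lem:avoid}]
We run the test of Section~2 with
\[\sD_1\coloneqq\{X:|X\cap Z|\le(1/2-0.47w)|Z|\},\qquad\sD_2\coloneqq\{X:|X|\le(1/2-w/100)n\}.\]
Hoeffding's inequality gives the running time. We must find a cut in $\sD_1$ whose complement is in $\sD_2$. Let $p_c\coloneqq|c\cap Z|/|Z|$.

Call the classes in (iii) \emph{fine}, and let $W\ge0.499$ be their total weight. Call the other classes outside $A$ \emph{coarse}. Note that $w\le0.501$. Put
\[\tau\coloneqq\frac12+\frac w{50},\qquad\alpha\coloneqq\frac{\tau-w}{1-w},\qquad\text{so that}\qquad0<\alpha\le\frac12-0.48w.\]

Choose a random set $A'$ of coarse classes that contains each one with probability $\alpha$, and whose weight is always within $w$ of its mean. This is standard pipage rounding \cite{AS04}. While two inclusion probabilities are fractional, change them at random, preserving their means and their weighted sum, so that one becomes integral. Then round the last one, whose class has weight at most $w$ by (ii).

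Let $f\coloneqq\tau-w-w(A')$, so $\E f=\alpha W$ and $|f-\alpha W|\le w$. We claim that $0\le f\le W$. If $w\le0.05$, then $f\ge\alpha W-w>0$, and otherwise $f\ge\tau-1+W>0$. If $w\le0.24$, then $f\le W/2+w\le W$, and otherwise $f\le\tau-w\le W$.

Order the fine classes by increasing $p_c/w_c$, and let $A''$ be the longest prefix of weight at most $f$. Then $w(A'')\ge f-w/100$, and $A''$ carries at most a fraction $f/W$ of the $p$-mass of the fine classes. The cut $S$ formed by $A\cup A'\cup A''$ therefore has $|S|\ge(1/2+w/100)n$, and
\[\E\frac{|S\cap Z|}{|Z|}\le\frac w{100}+\alpha\le\frac12-0.47w.\]
Some outcome gives the required cut.
\end{proof}

\section{Exceptional cuts}\label{sec:cuts}

\begin{proof}[Proof of Lemma~\ref{lem:cuts}]
Set $\theta\coloneqq M^{12}\sqrt\Delta$ and $\rho\coloneqq1/(M^{15}\sqrt\Delta)$. Let $\psi$ be the odd function whose derivative is $1$ on $[0,\theta]$, is $2-h/\theta$ at $h\in[\theta,2\theta]$, and is $0$ beyond $2\theta$. Thus $\psi$ is nondecreasing and $1$-Lipschitz, $|\psi|\le2\theta$, and $\psi'$ is $(1/\theta)$-Lipschitz.

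Identify subsets of $V$ with vectors $x\in\{\pm1\}^V$, where $+1$ marks the members. For $v\in R$, let $h_v(x)$ be the sum of $x_u$ over the neighbors $u$ of $v$ in $B$. Define
\[T(x)\coloneqq\sum_{v\in R}x_v\psi(h_v(x)),\qquad U(x)\coloneqq\sum_{v\in R}\psi(h_v(x)),\qquad N(x)\coloneqq|\{v\in R:|h_v(x)|>\theta/2\}|.\]
Call $x$ \emph{balanced} if $|\sum_vx_v|\le\rho n$. Call it \emph{exceptional} if it is balanced and violates at least one of
\begin{equation}\label{eq:typ}
|T(x)|\le\frac{400n}{M^3},\qquad|U(x)|\le\frac{24\sqrt\Delta\,n}{M^{15}},\qquad N(x)\le\frac{32n}{M^{27}}.
\end{equation}
The complement of an exceptional set is exceptional. We run the test of Section~2 with $\sD_1=\sD_2=\sD$, the downward closure of the exceptional sets.

\paragraph{Running time.}
Let $d\coloneqq4\rho n\ge\sqrt n$, and let $y$ be uniform in $\{\pm1\}^V$. We show that with probability at least $1/2$, every $x$ within Hamming distance $d$ of $y$ satisfies \eqref{eq:typ}. Note that $\sum_v|h_v(x)-h_v(y)|\le2\Delta d$ for all such $x$.

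With probability $1-o(1)$, all $|h_v(y)|$ are at most $\theta/4$, and then $N(x)\le8\Delta d/\theta$. Next, $U(y)$ has mean zero, and it has variance at most $n\Delta^2$ because one coordinate changes it by at most $2\Delta$. So with probability at least $15/16$ we have $|U(y)|\le4\Delta d$, and then $|U(x)|\le6\Delta d$.

For $T$, write
\[|T(x)|\le4\theta d+\Big|\sum_{v\in R}y_v\psi(h_v(y))\Big|+\Big|\sum_{v\in R}y_v\big(\psi(h_v(x))-\psi(h_v(y))\big)\Big|.\]
Condition on $y$ outside $R$. The middle term has expectation at most $2\theta\sqrt n$. By Theorem~\ref{thm:contr}, the expected maximum of the last term over $x$ is at most
\[2\,\E\max_x\Big|\sum_{v\in R}y_v(h_v(x)-h_v(y))\Big|\le4d\;\E\max_{u\notin R}\Big|\sum_{v:\,uv\in B}y_v\Big|\le4d\sqrt{2\Delta\ln2n}\le4\theta d.\]
By Markov's inequality, $\max_x|T(x)|\le100\theta d$ with probability at least $0.9$. These three bounds are exactly \eqref{eq:typ}.

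So at least half of the cube is at distance more than $4\rho n$ from every exceptional set. By concentration of measure, only $2^{n-\Omega(\rho^2n)}$ points are within distance $2\rho n$ of one. Every member of $\sD$ is such a point or has size less than $(1/2-\rho)n$. Hence $|\sD|\le2^{n-\Omega(\rho^2n)}$, as required.

To list the exceptional sets, try all of the at most $2^{2n/3}$ assignments outside $R$. Each fixes $U$ and $N$, and makes $T$ linear in the remaining coordinates. By sorting its coefficients, we can decide in polynomial time whether a partial assignment has an exceptional completion. Backtracking then lists the exceptional sets with polynomial delay, and a downward search lists $\sD$.

\paragraph{Correctness.}
We must show that some cut is exceptional. Suppose not, so that every balanced cut satisfies \eqref{eq:typ}. We describe a cut by signs $s_c$ on the classes. Call a class \emph{light} if $w_c\le w_0\coloneqq1/(M^{40}\sqrt\Delta)$, and \emph{heavy} otherwise. For $v\in R$, let $m_{vc}$ be the number of its $B$-neighbors in class $c$. Then $h_v(s)=\sum_cm_{vc}s_c$, and $m_{vc}=0$ for the class containing $v$.

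\medskip\noindent\emph{Step 1: few vertices have their neighbors concentrated in few classes.}
Call $v\in R$ \emph{clumped} if at least $\Delta/M^3$ of its edges go to classes with $m_{vc}>\theta/4$. We claim that at most $n/M^3$ vertices are clumped.

Suppose more are, and choose the signs $s_c$ independently and uniformly. A clumped vertex has $\sum_cm_{vc}^2\ge M^9\Delta^{3/2}/4$. By the Paley--Zygmund inequality, $|h_v(s)|\ge M^{4.5}\Delta^{3/4}/4$ with probability at least $3/16$. So with probability more than $1/10$, this holds for at least $3n/(32M^3)$ vertices. By (i), $\sum_cw_c^2\le M/\sqrt\Delta$, so $|\sum_cw_cs_c|\le4\sqrt M\Delta^{-1/4}$ with probability at least $15/16$. Fix signs with both properties.

By (ii), we can balance this cut by flipping light classes of total weight at most $3\sqrt M\Delta^{-1/4}$. The values $h_v$ change by at most $6\sqrt M\Delta^{3/4}n$ in total, so at most $48n/M^4$ of them change by more than $M^{4.5}\Delta^{3/4}/8$. This last quantity exceeds $\theta/2$. The balanced cut therefore has $N\ge n/(20M^3)$, contradicting \eqref{eq:typ}.

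\medskip\noindent\emph{Step 2: a random balanced cut.}
We first choose preliminary signs $\sigma_c$, and then cancel their imbalance by slightly biasing the light classes. Let $\kappa\coloneqq M^3/\sqrt\Delta$. Put $\kappa_c\coloneqq\kappa$ for light classes and $\kappa_c\coloneqq0$ for heavy ones, and let $u_c\coloneqq(1-\kappa_c)w_c$.

We group the classes into \emph{units}. Each class of $A$ is a unit by itself. Sort the other classes by decreasing $u_c$ and pair consecutive ones, leaving at most one single. Choose uniform signs $\sigma_c$, independently for different units, such that a pair with $u_c\ge u_{c'}$ has
\[\E\,\sigma_c\sigma_{c'}=-u_{c'}/u_c.\]

Let $Y\coloneqq\sum_cu_c\sigma_c$, and let $Y_c$ be the contribution to $Y$ of the unit containing $c$. A pair contributes variance $u_c^2-u_{c'}^2$, and these terms telescope. Thus (i) and (iii) give
\begin{equation}\label{eq:var}
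\operatorname{Var}Y\le M^2/\Delta+M/\Delta\le2M^2/\Delta.
\end{equation}
Let $W\ge1/2$ be the total weight of the light classes, and put $\beta\coloneqq-Y/W$. By Bernstein's inequality, $|\beta|\le\kappa/4$ except with probability $n^{-10}$.

Given $\sigma$ with $|\beta|\le\kappa$, choose the signs $s_c$ independently as follows. A heavy class has $s_c=\sigma_c$, and a light class has
\begin{equation}\label{eq:mean}
\E s_c=(1-\kappa)\sigma_c+\beta.
\end{equation}
If $|\beta|>\kappa$, just take $s=\sigma$. In the first case $\sum_cw_cs_c$ has conditional mean $Y+\beta W=0$. Its conditional variance is at most $4\kappa w_0=4\rho^2/M^7$, and each random term deviates by at most $2w_0$. By Bernstein's inequality again, $s$ is balanced except with probability $O(n^{-10})$. Events this unlikely change the expectations below by $o(1)$, and we ignore them. In particular,
\begin{equation}\label{eq:small}
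|\E\,T(s)|\le400n/M^3+o(1).
\end{equation}

\medskip\noindent\emph{Step 3: the expectation of $T$ is more negative than this.}
For $|b|\le\kappa$, let $\Psi_c(\sigma,b)$ be the conditional expectation of $\sum_{v\in R\cap c}\psi(h_v(s))$ when $b$ replaces $\beta$ in \eqref{eq:mean}. It does not depend on $\sigma_c$, and it is nondecreasing in every other $\sigma_{c'}$. Primes denote derivatives in $b$. Since $\Psi_c$ is multilinear in the means of the signs,
\begin{equation}\label{eq:der}
\Psi_c'=\sum_{v\in R\cap c}\ \sum_{c'\text{ light}}\tfrac12\,\E\big[\psi(h_v|_{s_{c'}=1})-\psi(h_v|_{s_{c'}=-1})\big]\ge0,
\qquad|\Psi_c''|\le\frac{w_cn\Delta^2}\theta.
\end{equation}
The second bound holds because the mixed derivative of $\E\psi(h_v)$ in the means of $s_{c'}$ and $s_{c''}$ has absolute value at most $m_{vc'}m_{vc''}/\theta$.

Given $\sigma$, the sign $s_c$ is independent of the values $h_v$ for $v\in c$. Hence
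\[\E\,T(s)=\sum_c(1-\kappa_c)\,\E[\sigma_c\Psi_c(\sigma,\beta)]+\E\Big[\beta\sum_{c\text{ light}}\Psi_c(\sigma,\beta)\Big].\]
By (ii), the heavy classes contribute at most $2\theta n/M^{40}$ to $|U|$. So by \eqref{eq:typ}, the last term has absolute value at most
\[\kappa\big(24\sqrt\Delta\,n/M^{15}+2\theta n/M^{40}\big)=O(n/M^{12}).\]

For the first sum, put $\beta_c\coloneqq\beta+Y_c/W$, which depends only on signs outside the unit of $c$. Condition on those signs, with $|\beta_c|\le\kappa/2$, and expand
\[\sigma_c\Psi_c(\sigma,\beta)=\sigma_c\Psi_c(\sigma,\beta_c)-\frac{\sigma_cY_c}W\,\Psi_c'(\sigma,\beta_c)+O\Big(\frac{Y_c^2\,w_cn\Delta^2}\theta\Big).\]
By (i) and \eqref{eq:var}, the error terms add up to $O(M^3\sqrt\Delta\,n/\theta)=O(n/M^9)$ in expectation.

Suppose $c$ has a partner $c'$, and let $-\pi\le0$ be the correlation of their signs. Then $\E[\sigma_c\mid\sigma_{c'}]=-\pi\sigma_{c'}$, so by monotonicity the first term has expectation at most zero. Also
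\[\E[\sigma_cY_c\mid\sigma_{c'}]=u_c-\pi u_{c'}\ge0,\]
whichever of $u_c,u_{c'}$ is larger. Since $\Psi'_c\ge0$, the second term has expectation at most zero as well.

If $c$ is a unit by itself, the first term has mean zero and the second equals $-(u_c/W)\Psi'_c(\sigma,\beta_c)\le0$. We keep only the classes of $A$, for which $(1-\kappa_c)u_c/W\ge1/(2M\Delta)$. Replacing $\beta_c$ by $\beta$ in these terms costs another $O(n/M^9)$. We obtain
\[\E\,T(s)\le-\frac1{2M\Delta}\sum_{c\in A}\E\,\Psi'_c(\sigma,\beta)+O(n/M^9).\]

In \eqref{eq:der}, a pair $(v,c')$ contributes exactly $m_{vc'}$ whenever $m_{vc'}\le\theta/4$ and $|h_v(s)|\le\theta/2$, since both arguments of $\psi$ then lie in $[-\theta,\theta]$. So each of the $n\Delta/M$ edges from (iii) contributes one, apart from the following:
\begin{itemize}[nosep]
\item at most $n\Delta/M^{40}$ edges to heavy classes;
\item at most $n\Delta/M^3$ edges at clumped vertices, by Step 1;
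\item at most $n\Delta/M^3$ edges at other vertices that go to a class with $m_{vc'}>\theta/4$;
\item at most $32n\Delta/M^{27}$ edges at vertices with $|h_v(s)|>\theta/2$, by \eqref{eq:typ}.
\end{itemize}
Therefore $\sum_{c\in A}\E\,\Psi'_c\ge n\Delta/(2M)$, and $\E\,T(s)\le-n/(5M^2)$. This contradicts \eqref{eq:small}. So some cut is exceptional, and the test accepts.
\end{proof}

\section*{AI Disclosure}
This paper, including its proofs, was written by an AI model. The proofs have not been formally verified.

\end{document}
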